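\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}\let\e=\varepsilon\let\vt=\vartheta
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Orientational order and grain boundaries]{Orientational order and grain boundaries in a second-order model for phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
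\maketitle

\begin{abstract}
We study the planar Coleman--Mizel, or Swift--Hohenberg, functionals
\[
F^k_\e(u)=\int_\Omega\Big(\frac{W(u)}{\e}-k\,\e|\nabla u|^2+\e^3|\nabla^2u|^2\Big)dx,
\qquad W(s)=\frac{(s^2-\beta)^2}{4},
\]
in the whole range of parameters in which oscillations have less energy than constants. We prove that a sequence whose energy exceeds the minimum by a bounded amount consists of stripes whose orientation converges strongly. This follows from a rigidity estimate, with optimal exponents, valid for arbitrary functions. We also determine, up to multiplicative constants, the $\Gamma$-limits of the excess energy at every orientation field of bounded variation. Bending the normal lines of the stripes has a linear cost, while a symmetric grain boundary costs the cube of its angle.
\end{abstract}

\noindent{\small{\bf Keywords}: second-order singular perturbation, stripes, grain boundaries, compactness, $\Gamma$-convergence.\\
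{\it Mathematics Subject Classification:} 49J45, 35B36, 35J35.}

\section{Introduction}
This paper concerns the oscillatory regime of the energy
\begin{equation}\label{F}
F^k_\e(u,\Omega):=\int_\Omega\Big(\frac{W(u)}{\e}-k\,\e|\nabla u|^2+\e^3|\nabla^2u|^2\Big)dx,
\qquad W(s):=\frac{(s^2-\beta)^2}{4},
\end{equation}
where $\Omega$ is a planar domain or a flat torus, $k>0$ and $\beta\in\R$. For $\beta=1$ it is the two-dimensional version of the model for second-order materials of Coleman, Marcus and Mizel \cite{CMM}. On a torus the Hessian may be replaced by the Laplacian, and \eqref{F} is then a rescaling of the Swift--Hohenberg energy.

Let $\beta=1$. For small $k$, Cicalese, Spadaro and Zeppieri \cite{CSZ} proved in one dimension that sequences of bounded energy converge to functions in $BV(I;\{\pm1\})$, and that the $\Gamma$-limit counts the jumps. Higher dimensions were treated by Chermisi, Dal Maso, Fonseca and Leoni \cite{CDFL}. Above the optimal interpolation constant $k_1$ of \cite{CSZ} the minimum diverges like $-1/\e$ and $L^1$ compactness is lost. In one dimension, periodic minimizers of the mean energy were studied in \cite{LM,MPT}.

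In the plane the oscillations have a direction, and this direction is the natural order parameter for $k>k_1$. Experiments and simulations show patches of curved stripes, separated by grain boundaries and containing dislocations. The accepted macroscopic description, due to Cross and Newell \cite{CN}, comes from a formal modulation ansatz. Its regularized form \cite{EINP,EV} is an energy of Aviles--Giga type for a multivalued phase. Particular grain boundaries have been constructed near the onset of instability by bifurcation methods \cite{HS}. We know of no published result which shows that general low-energy states of \eqref{F} have this structure. Already the one-dimensionality of minimizers is singled out as a challenging question in \cite{IZ}.

\medskip

Here we develop the compactness theory of \eqref{F} in the oscillatory regime, with no ansatz and no smallness assumption. Let $\lambda$ be the least mean energy of periodic functions of one variable, for $\e=1$. Our only hypothesis is
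\begin{equation}\label{hyp}
\lambda<\min W.
\end{equation}
For $\beta=1$ this means exactly $k>k_1$, and for $\beta\le0$ it means $k^2>-2\beta$. We consider the excess energy
\[
\cF_\e(u):=F^k_\e(u,\Omega)-\frac{\lambda|\Omega|}{\e}.
\]
A bound on $\cF_\e$ allows walls of finite total length, or $O(1/\e)$ point defects. To each $u$ we associate its \emph{director} $q=e^{2i\vt}$, where $(\cos\vt,\sin\vt)$ is the normal of the optimal stripe pattern closest to $u$ on $B_\e(x)$.

The central result, Theorem \ref{rigid}, states that on any torus, for every $u$ and every $h\in\R^2$,
\begin{equation}\label{main}
\int|q(x+h)-q(x)|^3dx\le C\,(\e+|h|)\,\cF_\e(u),\qquad C=C(k,\beta).
\end{equation}
Thus orientational order extends to the macroscopic scale. Both the cube and the linear dependence on $|h|$ are optimal. It follows that, on any Lipschitz domain and without boundary conditions, sequences with bounded excess are locally made of stripes and their directors converge strongly along subsequences (Theorem \ref{compact}).

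In Theorem \ref{gamma} we then show that, on a torus, the lower and upper $\Gamma$-limits of $\cF_\e$ at any $q\in BV$ are both comparable to
\begin{equation}\label{limit}
|\nu\cdot\widetilde D\vt|(\Omega)+\int_{S(q)}\big(|t|\,|\cos\phi|+|t|^3\big)\,d\mathcal H^1 .
\end{equation}
Here $\nu=(\cos\vt,\sin\vt)$, $\widetilde D\vt$ is the diffuse part of the derivative, and $S(q)$ is the jump set. The angle between the two grains is $2|t|\le\pi/2$, and $\phi$ is the angle between the normal to $S(q)$ and the bisector of their stripe normals. The linear terms account for dislocations, and the cubic term for walls across which the stripes bend without breaking.

\medskip

The main obstacle is that the excess density has no sign, so a bound on $\cF_\e$ gives no local information. In Section \ref{s:profile} we add a null Lagrangian which makes it nonnegative, with a remainder that detects curvature. The inequality $\cF_\e\geq0$ on tori is only the starting point. In Section \ref{s:cpt} the remainder is shown to control the squared distance from stripes, and hence the Cross--Newell energy of a phase defined outside a small set. An entropy argument which tolerates this set gives \eqref{main}.

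Several ideas come from earlier work. The null Lagrangian is built on a Weierstrass field of extremals. Calibrations for stripes in the sharp-interface Ohta--Kawasaki energy, also with a divergence term removing an indefinite remainder, are due to Reggiani \cite{R2}; see \cite{DR,R1} for other results on striped ground states of isotropic energies. Entropies and compactness for the Aviles--Giga functional go back to \cite{JK,ADM,DKMO}, and the unoriented case is treated in \cite{GMPS}. The cubic estimate adapts the interaction method of \cite{GP,GL}. Peletier and Veneroni \cite{PV} derived a line field from a different stripe-forming model, at an energy scale which excludes defects.

We do not identify the exact $\Gamma$-limit, and our upper bound is restricted to $BV$ directors.

\section{Notation and preliminaries}
We assume \eqref{hyp} throughout. Unless stated otherwise, constants depend only on $k$ and $\beta$. Functions on a flat two-dimensional torus $\T$ are identified with their periodic lifts. We set $V:=W-\lambda>0$ and
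\[
X(u,D):=\int_D\big(|\nabla^2u|^2-k|\nabla u|^2+V(u)\big)dx,\qquad X(u):=X(u,\T).
\]
Then $\cF_\e(u)=\e X(u(\e\,\cdot),\Omega/\e)$. The Euler--Lagrange operator is
\[
\mathcal L(u):=2\Delta^2u+2k\Delta u+V'(u).
\]
Weak $H^2_{\rm loc}$ solutions of $\mathcal L(u)=0$, and of its linearization at such a solution, are real analytic \cite{Mo}.

Let $s_0:=\sqrt{\max\{\beta,0\}}$, so that $V'\le0$ on $[0,s_0]$. Since $(2VV''-V'^2)'=2VV'''$, we have
\begin{equation}\label{sqrt}
2VV''>V'^2\quad\text{on }(s_0,\infty).
\end{equation}
Hence $\sqrt V$ is strictly convex there, and there is $b_0>s_0$ such that
\begin{equation}\label{b0}
V'<k\sqrt V\ \text{ on }[0,b_0),\qquad V'>k\sqrt V\ \text{ on }(b_0,\infty),\qquad V''>\tfrac{k^2}2\ \text{ on }[b_0,\infty).
\end{equation}

\begin{proposition}[Weighted interpolation]\label{interp}
Let $0\le\xi\le1$ be smooth, with $|\nabla\xi|+|\nabla^2\xi|\le M$. Suppose either that $\xi\in C_c^\infty(D)$, or that $D=\Omega/\e$ with $\Omega$ bounded and Lipschitz, $\e\le1$, and $\xi=1$ within distance $3$ of $\partial D$. For every $\gamma>0$ there is $C=C(\gamma,M,\Omega)$ such that, for $u\in H^2(D)$,
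\[
\int_D\big(\xi^6|\nabla u|^2+\xi^4u^2\big)\le\gamma\int_D\xi^8\big(|\nabla^2u|^2+u^4\big)+C\,|D\cap\{\xi>0\}|.
\]
\end{proposition}
\begin{proof}
In the first case, integration by parts and Young's inequality give $\int\xi^6|\nabla u|^2\le\gamma\int\xi^8|\nabla^2u|^2+C\int\xi^4u^2$. Then use $C\xi^4u^2\le\gamma\xi^8u^4+C'$ on $\{\xi>0\}$. In the second case, insert in this argument a cut-off which equals $1$ at distance at least $1$ from $\partial D$. On the remaining layer use the usual interpolation inequality on interior cones of height at most $1$ \cite[Chapter 5]{AF}.
\end{proof}

We write $Y\wedge Z:=Y_1Z_2-Y_2Z_1$. Let $Z:\T\to\mathbb C^2$ be Lipschitz, let $e$ be a unit vector, and put $Z^s:=Z(\cdot+se)$. Then
\begin{equation}\label{divcurl}
\frac d{ds}\int_\T i\,(Z^s-Z)\wedge\overline{(Z^s-Z)}=-2\im\int_\T\dv Z\;\overline{(Z^s-Z^{-s})}\cdot e^\perp .
\end{equation}
Indeed, for $e=e_1$ the Fourier mode $\hat Ze^{i\xi\cdot x}$ contributes $-4|\T|\,\xi_1\sin(\xi_1s)\im(\hat Z_1\overline{\hat Z_2})$ to both sides.

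Finally, we recall two facts about $BV$ maps on a parallelogram $P$.
\begin{itemize}
\item[(L)] Every $q\in BV(P;\mathbb S^1)$ is of the form $e^{2i\vt}$ with $\vt\in BV(P)$ \cite{DI}.
\item[(P)] If $q\in BV(P)$ takes finitely many values, there are maps $q_j\to q$ in $L^1$, with values in the same set and with polygonal jump sets, such that $\int_{S(q_j)}\psi(q_j^+,q_j^-,\mathbf n_j)\,d\mathcal H^1\to\int_{S(q)}\psi(q^+,q^-,\mathbf n)\,d\mathcal H^1$ for every continuous surface density $\psi$ \cite{BCG}.
\end{itemize}

\section{Optimal profile problem}\label{s:profile}

\subsection{A field of extremals}
We first show that concave arcs have nonnegative excess.

\begin{lemma}\label{arc}
Let $y\in C^2([0,T])$ be concave and nonnegative, with $y'(0)=0$ and $y'<0$ on $(0,T]$. Then $\int_0^T(y''^2-ky'^2+V(y))\ge0$, and the inequality is strict if $y(T)>0$.
\end{lemma}
\begin{proof}
For $\alpha,\sigma\ge0$ let $I(\alpha,\sigma)$ be the same integral for $w=\alpha+\sigma(y-y(T))$. The function $I$ is coercive, and $I(\alpha,0)>0$. Moreover $I(0,\sigma)\ge0$ by the definition of $\lambda$, as one sees by reflecting $w$ evenly at $0$ and oddly at $T$. It therefore suffices to show that $I>0$ at every critical point with $\alpha,\sigma>0$.

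At such a point $\int V'(w)=0$, so $\beta>0$ and $\alpha<\sqrt\beta<b:=w(0)$. Using also $\partial_\sigma I=0$, we get $I=\int\big(V(w)-\frac12(w-m)V'(w)\big)$ for every $m\in\R$. The choice $2m=b+\beta/b$ gives
\[
I=|\lambda|T+\frac14\int_0^T\varphi(w)\,dt,\qquad\varphi(s):=(s^2-\beta)(b-s)(s-\beta/b).
\]
On $[0,b]$, $\varphi$ is negative only in $(\beta/b,\sqrt\beta)$. By concavity, the density $\varrho=1/|w'|$ of the values of $w$ is nondecreasing on $(\alpha,b)$. Hence $\int\varphi(w)\,dt\ge\varrho(\sqrt\beta)\int_{\beta/b}^b\varphi$. The last integral is positive, because the weight $(b-s)(s-\beta/b)$ is symmetric about $m>\sqrt\beta$.
\end{proof}

For $b\ge b_0$ let $y=y(t;b)$ be the even solution of
\[
y''''+ky''+\tfrac12V'(y)=0,\qquad y(0)=b,\quad y''(0)=-\sqrt{V(b)}.
\]
It can be continued as long as $y$ stays bounded. We set
\begin{gather*}
p:=-y',\qquad n:=-y'',\qquad A:=\int_0^t(n^2-kp^2+V(y)),\\
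\omega:=\frac np,\qquad\mu:=\frac{n^2-V(y)}{p^2},\qquad c:=\frac{\mu+k}2,\qquad\ell:=\frac{2np-A}{p^2}.
\end{gather*}
The equation has the first integral
\begin{equation}\label{first}
2pn'=n^2-kp^2-V(y).
\end{equation}
From it and from the equation we obtain
\begin{gather}
n'=(c-k)p,\qquad2cp=\int_0^tV'(y),\qquad(\ell p^2)'=2\mu p^2,\label{ode1}\\
p\mu'=V'(y)-(\mu+k)n,\qquad(p^2\mu')'=-p^2\Big(V''(y)+\frac{\mu^2-k^2}2\Big).\label{ode2}
\end{gather}
In particular $\mu$ is even and analytic near $t=0$, with $\mu(0)=V'(b)/\sqrt{V(b)}-k$. For $b>b_0$ this is positive, and we let $(0,T(b))$ be the largest interval on which $y,p,\ell>0$.

\begin{lemma}\label{shape}
Let $b>b_0$.
\begin{itemize}
\item[(i)] On $(0,T(b))$ we have $n>0$, $A\geq0$ and $\ell\le2\omega$. Moreover $T(b)\le\pi/\sqrt k$, and at $T(b)$ either $y=0$ or $\ell=0$.
\item[(ii)] On $(0,T(b)]$ we have $\mu>0$ where $y\ge b_0$, and $\mu'<0$ where $\mu\ge0$. If $\ell(T(b))=0$, then $\mu<0$ and $\ell'<0$ at $T(b)$.
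\end{itemize}
\end{lemma}
\begin{proof}
Up to a first zero of $n$, Lemma \ref{arc} gives $A\ge0$, so $2np=A+\ell p^2>0$. Thus $n$ has no zero, and $p$ increases. By \eqref{first}, $\omega'\le-(\omega^2+k)/2$, which bounds $T(b)$. This proves (i).

While $y\ge b_0$, the second identity in \eqref{ode2} and \eqref{b0} give $\mu'<0$. At a zero of $\mu$ the first identity reads $p\mu'=V'-k\sqrt V$, so there is no such zero with $y\ge b_0$. If $y<b_0$ and $\mu\ge0$, then $(\mu+k)n\ge k\sqrt V>V'$, so again $\mu'<0$. Hence $\mu$ stays negative after it vanishes. The last assertion now follows from \eqref{ode1}.
\end{proof}

Let $J:=pp_b+ny_b$, which is the Jacobian of $(t,b)\mapsto(y,p)$ up to sign. Then $J(0)>0$ and $J'=pn_b+n'y_b$. Differentiating \eqref{first} in $b$ gives $J''=2\omega J'-\mu J$.

\begin{lemma}[Convexity]\label{convex}
On $(0,T(b)]$ we have $J>0$ and $r:=J'/J-\ell>0$.
\end{lemma}
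\begin{proof}
Put $z:=\ell'/2=\mu-\ell\omega$. As long as $J>0$,
\begin{equation}\label{ric}
r'=2(\omega-\ell)r-r^2+f,\qquad f:=\ell(\omega-\ell)-3z.
\end{equation}
We construct a nonnegative subsolution $\rho$ of this equation.

Where $z\le0$ we take $\rho=0$, and we must check that $f\ge0$. This is clear if $\ell\le\omega$. If $\omega\le\ell\le2\omega$, then $\mu\le\omega^2$ gives $f\ge(\ell-\omega)(3\omega-\ell)\ge0$.

Where $z>0$ we have $\mu>0$. Let $P:=\max\{V',0\}$ on $[0,\infty)$, with derivative $P_s$, both evaluated at $y$. Define
\[
e:=\frac{P-V'}{2p}\ge0,\qquad\kappa:=\frac1z\Big(c\omega-\frac P{2p}\Big),\qquad\rho:=\frac z{\omega+\kappa}.
\]
The product $\kappa z$ equals $-\mu'/2$ or $c\omega$, so $\kappa>0$ by Lemma \ref{shape}. From \eqref{ode1} and \eqref{ode2},
\begin{gather*}
\omega'=\mu-c-\omega^2,\qquad z'=-2z(\omega+\kappa)-2e-\ell\omega',\\
(\kappa z)'=-2\kappa z\omega-e\omega+c(\mu-c)+\tfrac12P_s .
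\end{gather*}
Insert these in $(\omega+\kappa)^2\rho'=(\omega+2\kappa)z'-z\omega'-(\kappa z)'$ and use $z=\mu-\ell\omega$. The result is
\begin{equation}\label{sub}
(\omega+\kappa)^2\big[\rho'-2(\omega-\ell)\rho+\rho^2-f\big]=Y^2-\mu\kappa^2-\tfrac12P_s-e(\omega+4\kappa),
\end{equation}
where $Y:=c+\ell\kappa$. Since $V=n^2-\mu p^2$ and $nY-\mu p\kappa=P/2$,
\[
V\,(Y^2-\mu\kappa^2)=(nY-\mu p\kappa)^2-\mu(n\kappa-pY)^2\le P^2/4 .
\]
By \eqref{sqrt}, the right-hand side of \eqref{sub} is nonpositive, and it is negative for small $t$.

The function $\rho$ is continuous and piecewise smooth. Near $t=0$, both $r$ and $\rho$ equal $\mu(0)t/3+O(t^3)$. Therefore
\[
(r-\rho)\,p^{-2}\exp\int_0^t(2\ell+r+\rho)
\]
starts from $0$ and is nondecreasing, strictly so for small $t$. Thus $r>\rho\ge0$ as long as $J>0$. But then $J'=(\ell+r)J>0$, so $J$ never vanishes.
\end{proof}

We call $a=a(s,p)$ \emph{admissible} if it is nonnegative and locally Lipschitz on $[0,\infty)^2$, of class $C^1$ for $p>0$, and convex and nondecreasing in $p$. We then define the continuous functions
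\[
n_a:=\tfrac12(a+pa_p),\qquad\cH_a:=V(s)-n_a^2+p^2(a_s-k).
\]

\begin{proposition}\label{field}
There is a continuous function $p_1$, which vanishes on $[b_0,\infty)$ and is smooth with $p_1'<0$ on $[0,b_0)$, such that the curves $(y,p)(t;b)$, with $b>b_0$ and $0<t<T(b)$, foliate
\[
\cO:=\{s>0,\ p>p_1(s)\}.
\]
Let $a:=A/p$ in $\cO$, extended by continuity and by $a(s,p):=a(s,p_1(s))$ for $p\le p_1(s)$. Then $a$ is admissible. In $\cO$ it is smooth, with $a_p=\ell>0$, $n_a=n$ and $\cH_a=0$. Where $p<p_1(s)$ we have $\cH_a>0$.
\end{proposition}
\begin{proof}
By Lemma \ref{convex}, $(s,p)=(y,p)$ are local coordinates for $0<t\le T(b)$. At a fixed level $s$ we have $dp/db=J/p>0$ and $\partial n/\partial p=J'/J$. The first variation formula and \eqref{first} give $dA=2n\,dp+2cp\,ds$. So, locally, $a=A/p$ satisfies
\begin{equation}\label{da}
a_p=\ell,\qquad a_s=\mu+k,\qquad n_a=n,\qquad\cH_a=0,\qquad pa_{pp}=2r>0 .
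\end{equation}

Let $I(s)$ be the open set of those $b>\max\{s,b_0\}$ whose extremal reaches the level $s$ with $\ell>0$ all along, the endpoint included. For $s\ge b_0$, Lemma \ref{shape} gives $I(s)=(s,\infty)$. In this case $p\to0$ and $a\to2\sqrt{V(s)}$ as $b\downarrow s$.

As $b\to\infty$, the functions $y(t/\sqrt b;b)/b$ converge smoothly to the even solution of $Y''''=-Y^3/2$ with $Y(0)=1$ and $Y''(0)=-1/2$. This solution has $Y''\le-1/2$ until it vanishes. By \eqref{ode1}, for large $b$ we then have $\mu>0$ until $y=0$. So $I(s)$ contains all large $b$, and the value of $p$ at level $s$ tends to infinity, locally uniformly in $s$.

Let $s<b_0$. Suppose that $[b_1,b_2)\subset I(s)$ and $b_2\notin I(s)$. Then $\ell$ vanishes on the extremal $b_2$ at some level $s'\in[s,b_0)$. This is impossible, because at level $s'$ the function $\ell$ is positive and increasing in $b\in[b_1,b_2)$. Hence $I(s)=(b(s),\infty)$ for some $b(s)\geq b_0$.

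On the extremal $b_0$ we have $\mu(0)=0$, so $\mu$ and $\ell$ are negative for small $t>0$ by \eqref{ode2}. Therefore $b(s)>b_0$. By Lemma \ref{shape}(ii), on the extremal $b(s)$ the function $\ell$ vanishes exactly at level $s$. Let $p_1(s)$ be the value of $p$ there. At this point $\ell_p>0$ and $p\ell_s=n\ell_p-\ell'>0$, so $p_1$ is smooth and $p_1'<0$. Each $b>b_0$ belongs to $I(s)$ for $s$ close to $b_0$, so $p_1(s)\to0$ as $s\uparrow b_0$. This gives the foliation.

Since $a_p=0$ at $p=p_1(s)$ for $s<b_0$, the extension is $C^1$ for $p>0$, and it is convex and nondecreasing in $p$. For bounded $b$, the ratio $p/t$ is bounded away from zero, so $\mu$ and $\ell$ are bounded by \eqref{ode1}. Thus $a$ is locally Lipschitz. Finally, for $p<p_1(s)$ we find $\cH_a=\mu_1(p^2-p_1^2)$, where $\mu_1<0$ is the value of $\mu$ at $(s,p_1(s))$.
\end{proof}

\subsection{Calibration}
For $v\in C^2$, at points where $v\neq0$ and $\nabla v\ne0$, put $\nu:=\nabla v/|\nabla v|$ and
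\[
\cN(v):=\nabla^2v+\sgn(v)\,n_a(|v|,|\nabla v|)\,\nu\otimes\nu .
\]

\begin{proposition}\label{calib}
Let $a$ be admissible. There is a continuous $\chi\ge0$ on $[0,\infty)^2$, positive exactly where $s,p,a_p>0$, such that for every $\T$ and every $v\in C^2(\T)$
\[
X(v)\ge\int_\T\cR(v),\qquad\cR(v):=\cH_a(|v|,|\nabla v|)+\chi(|v|,|\nabla v|)\,|\cN(v)|^2 .
\]
\end{proposition}
\begin{proof}
By approximation and Sard's theorem we may assume that $v$ is smooth and that $0$ is a regular value. Suppose first that $a$ is smooth, even and convex in $p\in\R$, and bounded below by a positive constant. Write $n=n_a$ and $\ell=a_p$.

Every integral curve of the vector field $-p\partial_s+n\partial_p$ through a point with $s\geq0$ meets $\{p=0\}$ exactly once, transversally. So the problem
\[
nG_p-pG_s=ap,\qquad G(s,0)=0,
\]
has a smooth solution, which is even in $p$. Write $G=p^2g$ and $G_p=2pm$. The functions $g$ and $m$ are smooth and even in $p$, and equal $1$ for $p=0$. Differentiating the equation in $p$, we find that along the integral curves
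\[
m'=\ell/2-n_pm .
\]
For $p\geq0$ we have $n_p=\ell+pa_{pp}/2\ge\ell\ge0$. Hence $m\ge0$ and $m'\le\ell(1/2-m)$, so that
\begin{equation}\label{m}
0\le m\le1,\qquad1-m\ge\tfrac12\Big(1-e^{-\int\ell}\Big),
\end{equation}
where the integral is taken along the curve, starting from $p=0$.

On $\{v\ge0\}$, with coefficients evaluated at $(v,|\nabla v|)$, consider
\[
Y:=a\nabla v+g\,(\Delta v\,\nabla v-\nabla^2v\,\nabla v).
\]
Where $p=|\nabla v|>0$, let $N,B,M$ be the entries of $\nabla^2v$ in the frame $(\nu,\nu^\perp)$, with $B$ off the diagonal. Then
\[
\dv Y=a_sp^2+2nN+aM+2m(NM-B^2)+G_sM,\qquad G_s=2nm-a.
\]
Consequently,
\begin{align*}
|\nabla^2v|^2-kp^2+V+\dv Y&=(N+n)^2+2m(N+n)M+M^2+2(1-m)B^2+\cH_a\\
&\ge(1-m)|\cN(v)|^2+\cH_a .
\end{align*}
Almost everywhere on $\{\nabla v=0\}$ the Hessian vanishes, and the left-hand side equals $V\ge\cH_a$.

On $\{v\le0\}$ we use the field associated with $-v$. The outward fluxes of the two fields through $\{v=0\}$ are $-(a+gM)p$ and $-(a-gM)p$. Their sum is negative. Integration gives the assertion with $1-m$ in place of $\chi$.

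For general $a$, extend it evenly in $p$ and apply this to $\gamma+(a*\varrho_\gamma)(s+\gamma,p)$, where $\varrho_\gamma$ is a radial mollifier supported in $B_{\gamma/2}$. As $\gamma\to0$, the corresponding functions $n$ and $\cH$ converge locally uniformly to $n_a$ and $\cH_a$. By \eqref{m}, on each compact subset of $\{s,p,a_p>0\}$ the function $1-m$ is bounded below by a positive constant for small $\gamma$. Choose $\chi$ below these constants and apply Fatou's lemma.
\end{proof}

From now on $a$ is the function of Proposition \ref{field}, so that $\cR\ge0$. By density, $X\ge0$ on $H^2(\T)$.

We have $\inf a=0$. Indeed, if $a\ge2\eta>0$, then $a-2\eta$ is admissible and $\cH_{a-2\eta}\ge\eta^2$. Proposition \ref{calib} would then contradict the definition of $\lambda$. Since $a(s,p)\geq2\sqrt{V(s)}$ for $s\ge b_0$, it follows that $a(s,p_1(s))=0$ for some $s<b_0$. Lemma \ref{arc} forces $s=0$. We define
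\[
U:=y(\cdot\,;b(0)),\qquad T:=T(b(0)).
\]
At $t=T$ we have $U=A=\ell=0$, and hence $U''=0$. So $U$ is even about $0$ and odd about $T$. It has minimal period $4T$ and mean energy $\lambda$. We denote by $\cS$ the set of \emph{stripes} $U(\theta)$, where the \emph{phase} $\theta$ is affine and $|\nabla\theta|=1$.

\begin{proposition}\label{liou}
If $v\in C^2(\R^2)$ solves $\mathcal L(v)=0$ and $\cR(v)\equiv0$, then $v\in\cS$.
\end{proposition}
\begin{proof}
The function $v$ is analytic, and $v\not\equiv0$ because $\cH_a(0,0)>0$.

Suppose that $(|v|,|\nabla v|)$ never lies in $\cO$. Then $\cH_a=0$ gives $|\nabla v|=p_1(|v|)$ everywhere. If $|v|\ge b_0$ on $\R^2$, then $v$ is a constant with $V'(v)\ne0$, which is absurd. Otherwise the gradient flow of $|v|$ reaches a zero of $v$ at which $\nabla v\ne0$. There $p_1(|v|)$ is not differentiable, since $p_1'(0)<0$. This is again a contradiction.

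So $(|v|,|\nabla v|)\in\cO$ on some ball, where we may assume $v>0$ because $-\cS=\cS$. On this ball $\nabla^2v=-n\,\nu\otimes\nu$. Thus $\nu$ is constant, and $v=y(\theta;b)$ for some $b>b_0$ and some phase $\theta$. By analyticity this holds on $\R^2$.

Consider $t$ slightly larger than $T(b)$. If $y(T(b))>0$, then $\ell<0$ there, so $p<p_1(y)$ and $\cH_a>0$. Hence $y(T(b))=0$. If $n(T(b))>0$, then $|y|''>0$ for these $t$, which excludes $(|y|,p)\in\cO$. So $p=p_1(|y|)$ on an interval, and this gives $|y|''=p_1p_1'<0$, a contradiction. Therefore $n(T(b))=0$. Then $\ell(T(b))=0$, that is, $b=b(0)$.
\end{proof}

\section{Compactness}\label{s:cpt}
For $u\in L^2_{\rm loc}(\R^2)$ let
\[
\delta_R(x)=\delta_R(u;x):=\min\Big\{1,\ \min_{S\in\cS}\|u-S\|_{L^2(B_R(x))}\Big\}.
\]
Choose measurably a phase $\theta_x$ of a stripe closest to $u$ in $L^2(B_1(x))$, making the choice of the stripe periodic if $u$ is. The director of $u$ is $q(x):=(\partial_1\theta_x+i\partial_2\theta_x)^2\in\mathbb S^1$.

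\begin{theorem}[Rigidity]\label{rigid}
For every flat torus $\T$, every $u\in H^2(\T)$, every $R\geq1$ and every $h\in\R^2$,
\begin{align}
\int_\T\delta_R^2\,dx&\le C_R\,X(u),\label{R1}\\
\int_\T|q(x+h)-q(x)|^3dx&\le C\,(1+|h|)\,X(u).\label{R2}
\end{align}
The constants do not depend on $\T$.
\end{theorem}

Estimate \eqref{main} is the rescaled form of \eqref{R2}.

\subsection{Distance from the stripes}
Let $\Gamma$ be the group of maps $\theta\mapsto\pm\theta+4Tj$, $j\in\Z$. The phases modulo $\Gamma$ form a compact surface. On it, $\theta\mapsto U(\theta)\in L^2(B_{1/2})$ is injective by analyticity. It is an immersion because $U'(\theta)$ and $(x\cdot\nabla^\perp\theta)U'(\theta)$ are linearly independent. Hence, for any two phases,
\begin{equation}\label{bilip}
\min_{\gamma\in\Gamma}\|\gamma\theta-\theta'\|_{C^1(B_R)}\le C_R\|U(\theta)-U(\theta')\|_{L^2(B_{1/2})} .
\end{equation}
Comparing the closest stripes on overlapping unit balls, we get $\delta_R(x)\le C_R\sum_z\delta_1(x+z)$, where $z$ ranges over $\frac12\Z^2\cap B_{R+1}$. In particular
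\begin{equation}\label{patch}
\int_\T\delta_R^2\le C_R\int_\T\delta_1^2 .
\end{equation}

\begin{lemma}\label{local}
Let $R_0:=4T+2$. For every $\eta>0$ there is $K$ such that every $v\in H^4_{\rm loc}(\R^2)$ satisfies
\[
\delta_1(v;0)^2\le\eta\,\delta_{R_0}(v;0)^2+K\int_{B_K}\big(|\mathcal L(v)|^2+\cR(v)\big).
\]
\end{lemma}
\begin{proof}
Suppose that $v_j$ violates the inequality with $K=j$, and let $\e_j:=\delta_{R_0}(v_j;0)\in(0,1]$. Then
\begin{equation}\label{contra}
\delta_1(v_j;0)^2>\eta\,\e_j^2,\qquad\int_{B_j}\big(|\mathcal L(v_j)|^2+\cR(v_j)\big)\le\e_j^2/j .
\end{equation}
Multiply $\mathcal L(v_j)$ by $\xi^8v_j$, with $\xi\in C_c^\infty$, and use Proposition \ref{interp}. This bounds $v_j$ in $H^2_{\rm loc}$. Elliptic regularity then bounds it in $H^4_{\rm loc}$, so a subsequence converges in $C^2_{\rm loc}$. The limit belongs to $\cS$ by Proposition \ref{liou}. Hence $\e_j\to0$.

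After rotations, a closest stripe to $v_j$ on $B_{R_0}$ is $S_j=U(x_1+t_j)$, with $t_j\to t_0\in[-2T,2T]$. Write $t=x_1+t_0$. The functions $\phi_j:=(v_j-S_j)/\e_j$ have norm one in $L^2(B_{R_0})$. They solve linear elliptic equations with bounded coefficients and right-hand sides tending to zero in $L^2$. So a subsequence converges in $C^2_{\rm loc}(B_{R_0})$ to an analytic solution $\phi$ of the equation linearized at $U(t)$.

For $t\in(0,T)\cup(T,2T)$ we have $(|U|,|U'|)\in\cO$. There $\chi>0$, the operator $\cN$ depends smoothly on its arguments, and it vanishes on stripes. By \eqref{contra}, its linearization vanishes on $\phi$:
\begin{equation}\label{lin}
\phi_{22}=0,\qquad\phi_{12}=\frac{U''}{U'}\phi_2,\qquad\phi_{11}+n_s\phi-\sgn(U)\,n_p\phi_1=0 .
\end{equation}
The first two equations and analyticity give $\phi=c_2x_2U'(t)+\psi(t)$ in $B_{R_0}$.

Restricting to $x_2=0$, we see that $\psi$ satisfies the third equation on both sides of $t=T$. The coefficients $n_s$ and $n_p$ have the same limits from both sides, and $n_p\to r(T)>0$ by Lemma \ref{convex}. The sign of $U$ changes, so $\psi'(T)=0$. The function $U'$ solves the same second-order equation on $(0,T]$, with $U''(T)=0\ne U'(T)$. Hence $\psi=c_1U'$.

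Thus $\phi=(c_1+c_2x_2)U'$ is tangent to $\cS$, and $\delta_1(v_j;0)=o(\e_j)$. This contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of \eqref{R1}]
Let $v$ minimize $X(v)+\|v-u\|^2_{L^2(\T)}$ over $H^2(\T)$. Then $\mathcal L(v)=2(u-v)$, so $v\in H^4(\T)\subset C^2(\T)$. By Proposition \ref{calib},
\[
\int_\T\big(\cR(v)+|v-u|^2\big)\le X(u).
\]
Apply Lemma \ref{local} at every point and integrate over $\T$. For small $\eta$, \eqref{patch} allows us to absorb the first term on the right. This proves \eqref{R1} for $v$, with $X(u)$ on the right-hand side. Finally, $\delta_R(u;x)\le\delta_R(v;x)+\|u-v\|_{L^2(B_R(x))}$.
\end{proof}

\subsection{Orientational order}
Put $\delta:=\delta_4$. For a small constant $\delta_0>0$ let
\[
G:=\{\delta<\delta_0\},\qquad\eta:=(1-\dist(\cdot,G))_+ ,
\]
with $\eta=0$ if $G$ is empty. By \eqref{R1}, $|\T\setminus G|\le CX(u)$. Also $|\nabla\eta|\le C\delta^2$.

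\begin{lemma}[Phase reduction]\label{phase}
Near $\operatorname{supp}\eta$ there is a smooth function $\theta$, locally defined modulo $\Gamma$, with the following properties. Write $\nabla\theta=e^\zeta\nu$, $\nu=(\cos\vt,\sin\vt)$ and $\tau=\nu^\perp$. Then
\begin{equation}\label{CN}
|\zeta|+|\nabla\zeta|+|\nabla\vt|+|q-e^{2i\vt}|\le C\delta,\qquad\nu\cdot\nabla\vt=\tau\cdot\nabla\zeta .
\end{equation}
\end{lemma}
\begin{proof}
Let $x\in G$, and let $\bar\theta$ be the phase of a closest stripe on $B_4(x)$. By \eqref{bilip}, for $z\in B_3(x)$ there is a unique representative of $\theta_z$ with $\|\theta_z-\bar\theta\|_{C^1(B_4(x))}\le C\delta(x)$. Fix a mollifier $\varrho\in C_c^\infty(B_1)$, and for $x'\in B_2(x)$ set
\[
\theta(x'):=\int\varrho(x'-z)\,\theta_z(x')\,dz .
\]
Then $\|\theta-\bar\theta\|_{C^2(B_2(x))}\le C\delta(x)$. For small $\delta_0$, the functions obtained from two points of $G$ agree on the overlap up to an element of $\Gamma$.

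The bound in \eqref{CN} at $x'\in G$ follows by taking $x=x'$. At $x'\notin G$ it follows from $\delta(x')\ge\delta_0$. The identity expresses $\operatorname{curl}\nabla\theta=0$.
\end{proof}

The angle $\vt$ is defined only modulo $\pi$, so we need $\pi$-periodic entropies. With $\mathbf e:=(1,i)\in\mathbb C^2$ and $j\ge1$, let
\[
\Phi_j(\vt):=\frac1{4i}\Big(\frac{e^{2ij\vt}}j\,\mathbf e+\frac{e^{2i(j+1)\vt}}{j+1}\,\bar{\mathbf e}\Big),\qquad\text{so that}\qquad\Phi_j'=e^{i(2j+1)\vt}\,\nu(\vt).
\]
We also regard $\Phi_j$ as a function of $e^{2i\vt}$. By \eqref{CN}, the Lipschitz fields $Z_j:=\eta\,\Phi_j(\vt)$ satisfy
\begin{equation}\label{ent}
\dv Z_j=\nabla\eta\cdot\Phi_j+\eta\,e^{i(2j+1)\vt}\,\tau\cdot\nabla\zeta .
\end{equation}

\begin{proof}[Proof of \eqref{R2}]
Let $h=|h|e$ and $w_j:=1/(2j+1)$. We estimate from both sides
\[
I(s):=\sum_{j\ge1}w_j\int_\T i\,(Z_j^s-Z_j)\wedge\overline{(Z_j^s-Z_j)} .
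\]
The series converges uniformly because $|\Phi_j|\le C/j$.

\emph{Lower bound.} Suppose that $x$ and $x+se$ lie in $G$. Put $t:=\vt(x+se)-\vt(x)$ and $\sigma_j:=\sin^2(jt)/j^2$. The summed integrand equals
\[
\frac12\sum_{j\ge1}w_j(\sigma_j-\sigma_{j+1})=\frac12\sum_{j\ge2}(w_{j-1}-w_j)(\sigma_1-\sigma_j).
\]
We have $\sigma_j\le\sigma_1$ for all $j$, and $\sigma_j\le\sigma_1/4$ for $j\ge2/|\sin t|$. So the sum is at least $|\sin t|^3/C$. At the other points, which form a set of measure at most $CX(u)$, the integrand is bounded. Since $|q-e^{2i\vt}|^3\le C\delta^2$ on $G$, we obtain
\[
\int_\T|q(x+h)-q(x)|^3dx\le C\,I(|h|)+CX(u).
\]

\emph{Upper bound.} Apply \eqref{divcurl} and \eqref{ent} to the $N$-th partial sum. The terms containing $\nabla\eta$ contribute at most $C\int\delta^2$ to its derivative. The remaining terms are constant multiples of
\begin{equation}\label{rest}
\int_\T\eta\,\eta^{\pm s}\,\big(K(\vt,\vt^{\pm s})\cdot e^\perp\big)\,\tau\cdot\nabla\zeta,\qquad
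K(\vt,\vt'):=\sum_{j\le N}w_j\im\big(e^{i(2j+1)\vt}\,\overline{\Phi_j(\vt')}\big).
\end{equation}
The kernel $K$ is bounded uniformly in $N$. So is
\[
\partial_{\vt'}K=\nu(\vt')\sum_{j\le N}\frac{\sin((2j+1)(\vt-\vt'))}{2j+1}.
\]
Adding the same angle to $\vt$ and $\vt'$ rotates $K$ by that angle. Hence $\partial_\vt K=K^\perp-\partial_{\vt'}K$ is bounded as well.

The vector $(K\cdot e^\perp)\tau$ is $\pi$-periodic in both angles, so we may integrate by parts in \eqref{rest}. By \eqref{CN}, the result is bounded by $C\int\delta\,(\delta+\delta^{\pm s})\le CX(u)$. Integrating in $s$ and letting $N\to\infty$, we get $I(|h|)\le C|h|X(u)$.
\end{proof}

\subsection{Bounded domains}
For $u_\e\in H^2(\Omega)$ let $q_\e(x)$ be the director of $u_\e(\e\,\cdot)$ at $x/\e$. We set $q_\e(x)=1$ if $B_\e(x)\not\subset\Omega$.

\begin{theorem}[Compactness]\label{compact}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, or a flat torus. Then $\inf\cF_\e$ stays bounded as $\e\to0$. If $\sup_\e\cF_\e(u_\e)<+\infty$, then along a subsequence
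\[
q_\e\to q\quad\text{in }L^p(\Omega)\text{ for all }p<\infty,\qquad q\in B^{1/3}_{3,\infty,{\rm loc}}(\Omega;\mathbb S^1).
\]
Moreover, for every $R$, the distance in $L^2(B_R)$ between $u_\e(x+\e\,\cdot)$ and the set of stripes with director $q(x)$ tends to zero in measure, as a function of $x$.
\end{theorem}
\begin{proof}
Let $\Omega$ be a domain and $D:=\Omega/\e$. The excess density of $U(x_1)$ is the $x_1$-derivative of a bounded function. So its integral over $D$ is $O(1/\e)$, and $\inf\cF_\e\le C(\Omega)$. On a torus the same bound follows by cutting off $U(x_1)$ near the boundary of a fundamental cell.

Let $u\in H^2(D)$. Take $\xi$ as in the second case of Proposition \ref{interp}, vanishing at distance larger than $4$ from $\partial D$, and set $w:=(1-\xi^8)u$. By convexity of the square,
\[
|\nabla^2w|^2\le(1-\xi^8)|\nabla^2u|^2+C(\xi^6|\nabla u|^2+\xi^4u^2).
\]
Estimating the other two terms directly and using Proposition \ref{interp}, we get
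\begin{align*}
X(w,D)&\le X(u,D)-\int_D\xi^8\Big(|\nabla^2u|^2+\frac{u^4}4\Big)+C\int_D(\xi^6|\nabla u|^2+\xi^4u^2)\\
&\le X(u,D)+C(\Omega)/\e .
\end{align*}
Place $D$ in a square torus whose side is a multiple of $4T$ and has order $1/\e$. Extend $w$ outside $D$ by $U(x_1)$, cut off in a unit layer around $D$. The extension satisfies $0\le\e X(w)\le\e X(u,D)+C(\Omega)$. In particular $\cF_\e\ge-C(\Omega)$.

Now take $u=u_\e(\e\,\cdot)$. The functions $u$ and $w$ agree outside a boundary layer of width $4$, so their directors can be chosen to agree outside a layer of width $5$. By Theorem \ref{rigid}, the rescaled director $\tilde q_\e$ of $w$ satisfies
\[
\int|\tilde q_\e(x+h)-\tilde q_\e(x)|^3dx\le C(\e+|h|),\qquad\int\delta_R(w;x/\e)^2dx\le C_R\,\e .
\]
The Kolmogorov--Riesz theorem gives the convergence, and the first bound passes to the limit. The last assertion follows from the second bound and \eqref{bilip}. On a torus these bounds hold directly for $u$.
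\end{proof}

\section{Estimates on the $\Gamma$-limit}
In this section $\Omega=\T$ is a fixed torus, so that there are no boundary layers. For $q\in L^1(\T;\mathbb S^1)$ define
\[
\cF'(q):=\inf\Big\{\liminf_{\e\to0}\cF_\e(u_\e):q_\e\to q\text{ in }L^1\Big\},
\]
and define $\cF''(q)$ in the same way with $\limsup$. Both functionals are lower semicontinuous in $L^1$. Consider the distribution
\[
\cD q:=\dv\Phi_1(q)=\frac1{4i}\Big((\partial_1+i\partial_2)q+\frac12(\partial_1-i\partial_2)q^2\Big).
\]
If $q=e^{2i\vt}\in BV$, the chain rule gives $|\cD q|=|\nu\cdot\widetilde D\vt|+\psi\,\mathcal H^1\llcorner S(q)$. To compute $\psi$, write the traces as $\vt^\pm=\bar\vt\pm t$ with $|t|\le\pi/4$. Let $\phi$ be the angle between $\nu(\bar\vt)$ and the normal to $S(q)$. Then
\[
\psi=\Big|\int_{-t}^te^{3is}\cos(s-\phi)\,ds\Big|=|\sin2t|\,\big(\cos^4t\cos^2\phi+\sin^4t\sin^2\phi\big)^{1/2}.
\]
Thus $|\cD q|(\T)$ is comparable to \eqref{limit}.

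\begin{theorem}\label{gamma}
There is $C=C(k,\beta)$ with the following properties. If $\cF'(q)<+\infty$, then $\cD q$ is a measure and
\[
|\cD q|(\T)+\sup_{h\ne0}\frac1{|h|}\int_\T|q(x+h)-q(x)|^3dx\le C\,\cF'(q).
\]
If $q\in BV(\T;\mathbb S^1)$, then $\cF''(q)\le C\,|\cD q|(\T)$.
\end{theorem}

For the upper bound we need the energy of a modulated stripe pattern.

\begin{lemma}\label{ansatz}
Let $K\subset\T$ be closed, and let $K_1$ be its unit neighbourhood. Let $\theta$ be smooth and locally defined modulo $\Gamma$ outside $K$, with $|\nabla\theta|+|\nabla^2\theta|\le M$. Then there is $u\in H^2(\T)$, equal to $U(\theta)$ outside $K_1$, such that
\[
X(u)\le C_M\int_{\T\setminus K}\big((|\nabla\theta|^2-1)^2+|\nabla^2\theta|^2\big)+C_M|K_1| .
\]
\end{lemma}
\begin{proof}
Let $A(t):=\int_0^t(U''^2-kU'^2+V(U))$, $B(t):=\int_0^tA$ and $P:=U'U''-A/2$. These functions are $2T$-periodic; $A$ and $P$ are odd, and $B$ is even. By \eqref{first}, $A'+P'=2U''^2-kU'^2$.

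Put $\sigma:=|\nabla\theta|^2-1$ and $N:=\nabla^2\theta\,\nabla\theta\cdot\nabla\theta$. Up to an error $O(\sigma^2+|\nabla^2\theta|^2)$, the excess density of $U(\theta)$ is
\[
A'(\theta)+(2U''^2-kU'^2)(\theta)\,\sigma+2(U'U'')(\theta)\,N .
\]
Up to an error of the same order, this is the divergence of the bounded, $\Gamma$-invariant field
\[
\big(A(\theta)+P(\theta)\sigma\big)\nabla\theta-B(\theta)\big(\Delta\theta\,\nabla\theta-\nabla^2\theta\,\nabla\theta\big).
\]
Take $u=\xi U(\theta)$, where $\xi$ is a cut-off which vanishes near $K$ and equals $1$ outside $K_1$. Multiply the above identity by $\xi$ and integrate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gamma}]
\emph{Part I: $\Gamma$-liminf.}
The translation estimate follows from \eqref{main}. For the measure bound, use the notation of Lemma \ref{phase} and set $Z:=Z_1-\eta\,\zeta e^{3i\vt}\tau$. By \eqref{CN} and \eqref{ent},
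\[
|Z-\Phi_1(q)|\le C\delta,\qquad|\dv Z|\le C\delta^2 .
\]
Apply this to $u_\e(\e\,\cdot)$ and rescale. By \eqref{R1}, we obtain fields which converge to $\Phi_1(q)$ in $L^1$ and whose divergences have $L^1$ norm at most $C\cF_\e(u_\e)$. The bound on $|\cD q|$ follows.

\medskip

\emph{Part II: $\Gamma$-limsup.}

\emph{Step 1: walls.}
Take two phases $\theta^\pm=z\cos t\pm x\sin t+c^\pm$ in orthonormal coordinates $(x,z)$, with $|t|\le\pi/4$ and $|c^\pm|\le4T$. We join them across a line, inside a strip of finite width. We compute the cost per unit length given by Lemma \ref{ansatz}.

(a) Across any line, we may include the line in $K$. The cost is $C$. This settles (c) and (d) below when $|t|$ is not small.

(b) If $t=0$, we interpolate the constants $c^\pm$ across any line over a width $w\geq1$. The cost is $C/w$, which is arbitrarily small.

(c) Across $\{x=0\}$, with $t\ne0$, the graphs of $\pm x\sin t+c^\pm$ meet at distance $O(1/|t|)$ from the line. We round off their corner over a width $1/|t|$. There $\big||\nabla\theta|^2-1\big|+|\nabla^2\theta|\le Ct^2$, so the cost is $C|t|^3$.

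(d) Across $\{z=0\}$, with $t\ne0$, we insert a row of dislocations. Let $\Sigma(x)\in[-2T,2T)$ be $\theta^+-\theta^-$ reduced modulo $4T$. It is a sawtooth of period $L=2T/|\sin t|$. Let $\varrho_r$ be an even mollifier supported in $(-r,r)$. Let $\xi$ be a cut-off with $\xi=1$ on $[0,1/2]$ and $\xi=0$ on $[1,\infty)$. Put $\theta=\theta^-$ for $z\le0$, and
\[
\theta=\theta^+-\xi(z/L^2)\,(\Sigma*\varrho_{\sqrt z})(x)\quad\text{for }z>0 .
\]
Let $K$ consist of the discs of radius $2$ around the points $(x_j,0)$, where the $x_j$ are the jumps of $\Sigma$.

For $z\le L^2/2$ we have $\theta=\theta^-$ modulo $4T$, except in the parabolic regions $|x-x_j|\le\sqrt z$. For $z\ge L^2$ we have $\theta=\theta^+$. What remains outside $K$ lies in $\{1\le z\le L^2\}$ and has width at most $C\sqrt z$ per period. There $|t|\le C/\sqrt z$, and the correction $\theta-\theta^+$ has $x$-derivative $O(z^{-1/2})$. Its $z$-derivative and its Hessian are $O(1/z)$. Hence $\big||\nabla\theta|^2-1\big|+|\nabla^2\theta|\le C/z$. Each period costs at most $C+C\int_1^\infty z^{-3/2}dz$, so the cost per unit length is $C|t|$.

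\emph{Step 2: polygonal directors.}
Let $q$ be constant on each cell of a finite polygonal partition. Subdivide the cells into convex ones, and choose an affine phase with the prescribed director on each cell of $\T/\e$.

Replace each edge with $t\ne0$ by a fine staircase of segments of types (c) and (d), leaving short pieces of type (a) at its ends. Per unit length of the edge, the segments of type (d) have total length $|\cos\phi|$, and those of type (c) have total length at most $1$. On the edges with $t=0$ we use (b).

Add to $K$ a disc around each vertex, with radius independent of $\e$ and so large that the strips are disjoint outside these discs. The discs contribute $O(\e)$ to $\cF_\e$. The function given by Lemma \ref{ansatz} is an exact stripe away from the edges, so its directors converge. Now let $\e\to0$, then $w\to\infty$, and finally refine the staircases and shrink the end pieces. By lower semicontinuity,
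\[
\cF''(q)\le C\int_{S(q)}\big(|t||\cos\phi|+|t|^3\big)d\mathcal H^1\le C|\cD q|(\T).
\]

\emph{Step 3: approximation.}
Let $q\in BV(\T;\mathbb S^1)$, and choose a fundamental cell $P$ with $|Dq|(\partial P)=0$. If $q$ takes finitely many values, we apply (P). The convergence is strict in $BV(P)$, so the traces converge and the jumps created along $\partial P$ have vanishing cost. Step 2 then gives the assertion.

In general, write $q=e^{2i\vt}$ on $P$ by (L). For $\gamma=\pi/N$ and $\alpha\in[0,\gamma)$, let $\vt_\alpha$ be $\vt$ rounded to the nearest point of $\alpha+\gamma\Z$. Then $q_\alpha:=e^{2i\vt_\alpha}$ takes at most $N$ values, and $|q_\alpha-q|\le\gamma$.

Outside $S(\vt)$, the function $\vt_\alpha$ jumps by $\gamma$ across the reduced boundaries of the sets $\{\vt>s\}$, for $s\in\alpha+\gamma/2+\gamma\Z$. There $\psi\le\gamma|\nu(s)\cdot\mathbf n|+C\gamma^2$. The coarea formula gives
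\[
\frac1\gamma\int_0^\gamma|\cD q_\alpha|(P\setminus S(\vt))\,d\alpha\le|\nu\cdot\widetilde D\vt|(P)+C\gamma|D\vt|(P).
\]
On $S(\vt)$, the average in $\alpha$ of $|\vt_\alpha^+-\vt_\alpha^-|$ equals $|\vt^+-\vt^-|$. By dominated convergence, the average of $|\cD q_\alpha|(S(\vt))$ tends to $|\cD q|(S(\vt))$ as $N\to\infty$. The contribution of $\partial P$ is $O(\gamma)$.

Hence we can choose $\alpha_N$ with $\limsup_N|\cD q_{\alpha_N}|(\T)\le|\cD q|(\T)$. Lower semicontinuity of $\cF''$ concludes the proof.
\end{proof}

\begin{remark}[Optimality]
On the unit square torus let $\vt=\pi/2+t$ for $0<x_1<1/2$, and $\vt=\pi/2-t$ for $1/2<x_1<1$. Theorem \ref{gamma} gives $\cF''(q)\le C|t|^3$. On the other hand, $\int|q(x+he_1)-q(x)|^\gamma dx$ is comparable to $|h||t|^\gamma$ for $|h|\le1/2$. So in \eqref{main} the exponent $3$ cannot be lowered, and $|h|$ cannot be replaced by $o(|h|)$.

The energy scale in Theorem \ref{compact} is also optimal. Given any $M_\e\to\infty$, take $j$ alternating bands of this kind, with $t$ fixed and $j\to\infty$ slowly. This produces a sequence with $\cF_\e(u_\e)\le M_\e$ whose directors have no strongly convergent subsequence.
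\end{remark}

\begin{thebibliography}{99}
\bibitem{AF} R.A. Adams, J.J.F. Fournier, \emph{Sobolev Spaces}, 2nd ed., Academic Press, 2003.
\bibitem{ADM} L. Ambrosio, C. De Lellis, C. Mantegazza, Line energies for gradient vector fields in the plane, \emph{Calc. Var. PDE} 9 (1999).
\bibitem{BCG} A. Braides, S. Conti, A. Garroni, Density of polyhedral partitions, \emph{Calc. Var. PDE} 56 (2017).
\bibitem{CDFL} M. Chermisi, G. Dal Maso, I. Fonseca, G. Leoni, Singular perturbation models in phase transitions for second-order materials, \emph{Indiana Univ. Math. J.} 60 (2011).
\bibitem{CSZ} M. Cicalese, E.N. Spadaro, C.I. Zeppieri, Asymptotic analysis of a second-order singular perturbation model for phase transitions, arXiv:0911.0786.
\bibitem{CMM} B.D. Coleman, M. Marcus, V.J. Mizel, On the thermodynamics of periodic phases, \emph{Arch. Ration. Mech. Anal.} 117 (1992).
\bibitem{CN} M.C. Cross, A.C. Newell, Convection patterns in large aspect ratio systems, \emph{Physica D} 10 (1984).
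\bibitem{DR} S. Daneri, E. Runa, A rigorous approach to pattern formation for isotropic isoperimetric problems with competing nonlocal interactions, arXiv:2406.13773.
\bibitem{DI} J. D\'avila, R. Ignat, Lifting of $BV$ functions with values in $S^1$, \emph{C. R. Math. Acad. Sci. Paris} 337 (2003).
\bibitem{DKMO} A. DeSimone, R.V. Kohn, S. M\"uller, F. Otto, A compactness result in the gradient theory of phase transitions, \emph{Proc. Roy. Soc. Edinburgh A} 131 (2001).
\bibitem{EINP} N.M. Ercolani, R. Indik, A.C. Newell, T. Passot, The geometry of the phase diffusion equation, \emph{J. Nonlinear Sci.} 10 (2000).
\bibitem{EV} N.M. Ercolani, S.C. Venkataramani, A variational theory for point defects in patterns, \emph{J. Nonlinear Sci.} 19 (2009).
\bibitem{GL} F. Ghiraldin, X. Lamy, Optimal Besov differentiability for entropy solutions of the eikonal equation, \emph{Comm. Pure Appl. Math.} 73 (2020).
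\bibitem{GMPS} M. Goldman, B. Merlet, M. Pegon, S. Serfaty, Compactness and structure of zero-states for unoriented Aviles--Giga functionals, \emph{J. Inst. Math. Jussieu} 23 (2024).
\bibitem{GP} F. Golse, B. Perthame, Optimal regularizing effect for scalar conservation laws, \emph{Rev. Mat. Iberoam.} 29 (2013).
\bibitem{HS} M. Haragus, A. Scheel, Grain boundaries in the Swift--Hohenberg equation, \emph{European J. Appl. Math.} 23 (2012).
\bibitem{IZ} R. Ignat, H. Zorgati, Dimension reduction and optimality of the uniform state in a Phase-Field-Crystal model involving a higher order functional, arXiv:1812.09200.
\bibitem{JK} W. Jin, R.V. Kohn, Singular perturbation and the energy of folds, \emph{J. Nonlinear Sci.} 10 (2000).
\bibitem{LM} A. Leizarowitz, V.J. Mizel, One dimensional infinite-horizon variational problems arising in continuum mechanics, \emph{Arch. Ration. Mech. Anal.} 106 (1989).
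\bibitem{MPT} V.J. Mizel, L.A. Peletier, W.C. Troy, Periodic phases in second-order materials, \emph{Arch. Ration. Mech. Anal.} 145 (1998).
\bibitem{Mo} C.B. Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I, \emph{Amer. J. Math.} 80 (1958).
\bibitem{PV} M.A. Peletier, M. Veneroni, Stripe patterns in a model for block copolymers, \emph{Math. Models Methods Appl. Sci.} 20 (2010).
\bibitem{R1} D. Reggiani, Global minimality of lamellae for isotropic Ohta--Kawasaki and Yukawa energies, arXiv:2610.08485.
\bibitem{R2} D. Reggiani, A calibration approach to lamellar minimizers of the Ohta--Kawasaki and Yukawa energies, arXiv:2612.39434.
\end{thebibliography}
\end{document}
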